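\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Chirality and Supertransitivity at a Triple Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the chirality of every subfactor planar algebra of index greater than $4$ with annular multiplicities $*10$. It is $1$, except for the Haagerup and extended Haagerup planar algebras. In finite depth we deduce that the supertransitivity is bounded in terms of the index, and is at most $5$ if the index is an integer.
\end{abstract}

\section{Introduction}

Suppose that a subfactor planar algebra of index $\delta^2>4$ first differs from Temperley-Lieb in the $n$-box space, and there by one dimension. Each principal graph then begins with a triple point, and rotation acts on the new dimension by a root of unity $\omega$, the chirality. Jones \cite[Theorem 5.1.11]{J} treated annular multiplicities $*10$. He showed that $n$ is even, that one graph has a univalent vertex at depth $n$, and that the ratio $r$ of the two dimensions at depth $n$ on the other graph satisfies
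\begin{equation}\label{jones}
r+\frac1r=2+\frac{2+\omega+\omega^{-1}}{[n][n+2]}.
\end{equation}
Snyder \cite{S} obtained (\ref{jones}) from the univalent vertex alone, and Penneys \cite{Pe} found corresponding formulae for many other triple points. These results compute $\omega$ when the dimensions are known, but do not say which values occur. That was known for index at most $5\frac14$ from the classification \cite{JMS,AMP}. Morrison \cite{M} settled it for $*10$ with $n=4$, under a further hypothesis on the graph at depth $6$.

We work throughout under Snyder's hypothesis, which includes $*10$. Our first result, theorem \ref{main}, has no restriction on the index or the depth:
\begin{quote}
\emph{Apart from the Haagerup and extended Haagerup planar algebras, $\omega=1$ and $r=\frac{[n+1]+1}{[n+1]-1}$.}
\end{quote}
With these two exceptions, then, the triple-single inequality of \cite[Corollary 3.2]{MPPS} is an equality. The proof uses the quadratic tangle in which two generators share $n-2$ strings, familiar from the jellyfish relations of \cite{BMPS,PP}. Its lowest weight part turns out to be very nearly a rotational eigenvector with eigenvalue $\omega$. But $\omega$ has order dividing $n/2$, while on this vector the rotation has order dividing $n/2+1$.

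When $\omega=1$ we construct a second subfactor (theorem \ref{second}). It is a deformation of a tight spherical design in the sense of \cite{DGS}, and the dimensions of some of its bimodules are the weights of a quadrature formula. In finite depth these weights are algebraic integers. This leads to theorem \ref{bound}:
\begin{quote}
\emph{In finite depth, $n\le 6$ if the index is an integer. In general $n\le Cm\log m$, where $C$ is an absolute constant and $m=2+\min(\log\delta^2,[\mathbb Q(\delta^2):\mathbb Q])$.}
\end{quote}
The arithmetic bounds of \cite{CMS,CG} concern graphs obtained by lengthening the arms of one fixed graph. Here the graph beyond the triple point is arbitrary. The use of the arithmetic of orthogonal polynomials is modelled on the nonexistence theorems for tight designs \cite{BD}.

One would like to know that $n\le8$ always. We have not proved this. Theorem \ref{main} gives it when $\omega\neq1$, but for $\omega=1$ our bounds need finite depth, and in general they depend on the index.

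\section{Planar Algebras}

\subsection{Conventions.}
Our notation is that of \cite{J}. Thus $P$ is a subfactor planar algebra, $P_m=P_{m,+}$, $\delta=q+q^{-1}$ with $q>1$, and $[m]=(q^m-q^{-m})/(q-q^{-1})$. The inner product is $\langle A,B\rangle=\Tr(A^*B)$, and $\E$ is the partial trace on the right. The Jones-Wenzl projection of either shading is $p_m$, so that
$$\Tr(p_m)=[m+1],\qquad \E(p_m)=\tfrac{[m+1]}{[m]}p_{m-1},\qquad p_{m+1}=p_m-\tfrac{[m]}{[m+1]}p_mE_mp_m.$$
We write $AB$ for $A$ above $B$, $\otimes$ for juxtaposition and $1_m$ for $m$ vertical strings. A cup and a cap are $\cup$ and $\cap$, and nested pairs of them are $\Cup$ and $\Cap$. The one-click rotation is
$$\F(A)=(1_m\otimes\cap)(1\otimes A\otimes1)(\cup\otimes1_m),$$
and $\rho=\F^2$. We need two more facts, from \cite{FK} and \cite[\S4.5]{J} respectively:
\begin{gather}
p_m=(p_{m-1}\otimes1)\sum_{l=1}^m(-1)^{m-l}\frac{[l]}{[m]}E_{m-1}E_{m-2}\cdots E_l,\label{clasp}\\
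\langle p_m,\rho^{\pm1}(p_m)\rangle=\frac{\delta[m+1]}{[m-1][m]}.\label{rotjw}
\end{gather}

\subsection{Triple points with a univalent vertex.}
\begin{definition}
Let $n\ge2$. We call $P$ \underline{triple-single at depth $n$} if $\delta>2$, $P$ is $(n-1)$-supertransitive with multiplicity one, and one of its principal graphs has a univalent vertex at depth $n$.
\end{definition}

By \cite{J} this covers all planar algebras with $\delta>2$ and annular multiplicities $*10$. Examples with $\omega=1$ are the Fuss-Catalan algebras with one parameter $\sqrt2$ ($n=2$), the partition planar algebras ($n=4$) and the Asaeda-Haagerup planar algebra ($n=6$). The Haagerup ($n=4$) and extended Haagerup ($n=8$) planar algebras have $r=1$, hence $\omega=-1$.

\section{Inner product formulae.}

\subsection{Setup.}\label{setup}
From now on $P$ is triple-single at depth $n$. Passing to the dual if necessary, let the univalent vertex be the projection $y\le p_n$ in $P_{n,+}$. Then $\Tr(y)=[n]/\delta$, $\Tr(p_n-y)=[n+2]/\delta$ and $\E(y)=p_{n-1}/\delta$. So $\delta\,yE_ny$ is a subprojection of $y\otimes1$ with the same trace, and
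\begin{equation}\label{uni}
y\otimes1=\delta\,yE_ny.
\end{equation}
Define a self-adjoint unit vector $R$, orthogonal to Temperley-Lieb, by
$$y=ap_n+bR,\qquad a=\frac{[n]}{\delta[n+1]},\qquad b=\frac1\delta\sqrt{\frac{[n][n+2]}{[n+1]}}.$$
Every cap kills $R$. Choose a square root $\sigma$ of $\omega$. Then $\check R=\sigma^{-1}\F(R)$ is self-adjoint and $\F(\check R)=\sigma R$. Put
$$s=\sigma+\sigma^{-1},\qquad c=q^{n+1}+q^{-n-1},\qquad c'=q^{n+2}+q^{-n-2},\qquad \kappa=\frac1{\delta b},$$
and let $\beta=\Tr(R^3)$, $\alpha=\Tr(\check R^3)$. Since $c=[n+2]-[n]$ we have
$$\beta=\frac{1-2a}{b}=\frac{\kappa c}{[n+1]}.$$
In $P_{n,-}$ write $p_n=e+f$, a sum of minimal projections with $r=\Tr(f)/\Tr(e)\ge1$. The same calculation gives $\alpha^2=(r+r^{-1}-2)/[n+1]$.

\subsection{Partial traces of linear tangles.}
Let $R_i$ be $R$ for $i$ even and $\check R$ for $i$ odd. For $m=n+i+j$ set
$$Z_{i,j}=p_m(1_i\otimes R_i\otimes1_j)p_m\in P_m.$$

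\begin{lemma}\label{ptr}
Omitting terms with a negative index,
\begin{align*}
[m]^2\,\E(Z_{i,j})={}&[j][m+n+i+1]\,Z_{i,j-1}+(-1)^ns[i][n+i]\,Z_{i-1,j}\\
&-[i-1][i]\,Z_{i-2,j+1}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\cap_l$ be the cap on strings $l$ and $l+1$. By (\ref{clasp}) and its adjoint the left side is
$$\sum_{l,l'=1}^m(-1)^{l+l'}[l][l']\;p_{m-1}\cap_l(1_i\otimes R_i\otimes1_{j+1})\cap_{l'}^*\,p_{m-1}.$$
A term vanishes if a cup or cap meets $R_i$ or $p_{m-1}$. Three kinds remain.

If $l,l'\ge n+i$, $|l-l'|\le1$ and $(l,l')\ne(n+i,n+i)$, the term is a multiple of $Z_{i,j-1}$. The coefficients add up to
$$\sum_{l=n+i+1}^m(\delta[l]^2-2[l-1][l])=[m][m+1]-[n+i][n+i+1],$$
which is $[j][m+n+i+1]$. If $l,l'\le i$, $|l-l'|\le1$ and $(l,l')\ne(i,i)$, we get $Z_{i-2,j+1}$, with total coefficient $\sum_{l=1}^{i-1}(\delta[l]^2-2[l][l+1])=-[i-1][i]$. Finally the two terms with $\{l,l'\}=\{i,n+i\}$ replace $R_i$ by $\F^{\pm1}(R_i)=\sigma^{\pm1}R_{i-1}$, and give the multiple of $Z_{i-1,j}$.
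\end{proof}

This recovers quickly what we need from \cite{J,S}.

\begin{proposition}\label{one}
We have $RE_nR=p_{n+1}/[n+2]+\kappa Z_{0,1}$. Moreover $n=2k$ is even, $\omega^k=1$, $\alpha=\beta s/c$, and (\ref{jones}) holds.
\end{proposition}
\begin{proof}
Compressing (\ref{uni}) by $p_{n+1}$ gives $ap_{n+1}+bZ_{0,1}=\delta b^2RE_nR$, which is the first formula. The left partial trace of $RE_nR$ is $\F^{-1}(R)\F(R)=\check R^2$. So
$$\alpha=\Tr(RE_nR\,Z_{1,0})=\kappa\Tr(R\,\E(Z_{1,0}))=(-1)^n\beta s/c,$$
and squaring gives (\ref{jones}). Now $\F^n$ is a trace-preserving anti-isomorphism. If $n$ were odd it would send $R$ to $\pm\check R$, forcing $|s|=c>2$. So $n=2k$. As $y$ and $p_n-y$ have different traces, $\rho^k$ fixes $y$, and $\omega^k=1$.
\end{proof}

\subsection{Projection onto the lowest weight space.}
For $A,B\in P_n$ define the quadratic tangle
$$\Phi(A,B)=(A\otimes1_2)(1_{n-2}\otimes\Cup\Cap)(B\otimes1_2)\in P_{n+2}.$$
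The two boxes share $n-2$ strings. All the top boundary points are joined to $A$ and all the bottom ones to $B$. Let $\Pi$ be the orthogonal projection of $P_{n+2}$ onto the elements killed by every cap. It commutes with $\rho$. It kills any diagram containing at most one $R$ or $\check R$, since such a diagram has a string joining adjacent boundary points. Put
$$x=\Phi(R,R),\qquad v=\Pi x.$$
The half turn fixes $x$, so $\rho^{k+1}v=v$.

\begin{proposition}\label{norm}
\begin{align*}
\|v\|^2&=\frac{\delta c}{[n-1][n+3]}-\frac{[n+2]}{\delta[n][n+1]}\cdot\frac{2cc'-\delta s^2}{c'^2-s^2}\\
&\ge\frac{\delta c}{[n-1][n+3]}-\frac{2c\,[n+2]}{\delta c'[n][n+1]}.
\end{align*}
\end{proposition}
\begin{proof}
Lemma \ref{ptr} gives
\begin{align*}
[n+2]^2\E(Z_{0,2})&=\delta[2n+3]Z_{0,1},\\
[n+2]^2\E(Z_{1,1})&=s[n+1]Z_{0,1}+[2n+4]Z_{1,0},\\
[n+2]^2\E(Z_{2,0})&=-\delta Z_{0,1}+s\delta[n+2]Z_{1,0}.
\end{align*}
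Let $Z=Z_{0,2}+Z_{2,0}-(s\delta/c')Z_{1,1}$. Using $[2n+4]=c'[n+2]$ and $[2n+3]-1=c'[n+1]$ we find
$$\E(uZ)=\kappa Z_{0,1},\qquad\text{where}\quad u=\frac{\kappa c'[n+2]^2}{\delta[n+1](c'^2-s^2)}.$$
Since $\E(x)=RE_nR$, proposition \ref{one} shows that $x-p_{n+2}/[n+3]-uZ$ is killed by the cap on the right. It is fixed by the half turn, so it is killed by the cap on the left as well. Caps on the top or bottom kill each of its terms. Hence it is equal to $v$, and $\|v\|^2=\Tr(xv)$.

Now $\Tr(x)=1$, and $\E^2(R^2)=p_{n-2}/[n-1]$ gives $\Tr(x^2)=1/[n-1]$. Also $\Tr(xZ_{0,2})=\Tr(xZ_{2,0})=\beta$ and $\Tr(xZ_{1,1})=\alpha$. Therefore
$$\|v\|^2=\frac1{[n-1]}-\frac1{[n+3]}-u\beta\Big(2-\frac{\delta s^2}{cc'}\Big).$$
The formula follows from $[n+3]-[n-1]=\delta c$ and $\kappa\beta=c/([n][n+2])$. The inequality holds because $2c\le\delta c'$.
\end{proof}

\subsection{The rotation.}
\begin{proposition}\label{near}
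$$\|\rho v-\omega v\|^2\le|1-\omega|^2\,\frac{\delta^3[n+1]}{[n-1][n][n+2]^2}.$$
\end{proposition}
\begin{proof}
Let $T=\Cap\otimes1_{n-2}\otimes\Cup$ and consider
$$D=(y\otimes1_2)(1_2\otimes y),\qquad D'=(y\otimes1_2)\,T\,(1_2\otimes y).$$
By isotopy $\rho D=\Phi(\rho y,y)$ and $D'=\Phi(y,\rho^{-1}y)$. Expanding $y=ap_n+bR$ gives $\Pi D=b^2\omega\rho^{-1}v$ and $\Pi D'=b^2\bar\omega v$. Thus
\begin{equation}\label{diff}
b^2\|\rho v-\omega v\|=\|\Pi(\bar\omega D-D')\|\le\|\bar\omega D-D'\|.
\end{equation}
Closing two strings of $y$ on either side gives $\Tr(y)p_{n-2}/[n-1]$, so
$$\|D\|^2=\|D'\|^2=\frac{\Tr(y)^2}{[n-1]}.$$
Put $\eta=\delta/([n][n+1])$, so that $1-\eta=[n-1][n+2]/([n][n+1])$. Another isotopy and (\ref{rotjw}) give
\begin{align*}
\langle D,D'\rangle&=\Tr\big((1_2\otimes y)(y\otimes1_2)T\big)=\Tr(y\,\rho^{-1}(y))\\
&=a^2\frac{\delta[n+1]}{[n-1][n]}+b^2\bar\omega=\|D\|^2\big(\eta+(1-\eta)\bar\omega\big).
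\end{align*}
Hence $\|\bar\omega D-D'\|^2=\eta\,|1-\omega|^2\|D\|^2$. Now substitute in (\ref{diff}).
\end{proof}

\section{Applications to subfactors.}

\subsection{Chirality.}
\begin{theorem}\label{main}
Let $P$ be triple-single at depth $n$. Unless $P$ is the Haagerup or extended Haagerup planar algebra or the dual of one of them, $\omega=1$ and
$$\Tr(e)=\frac{[n+1]-1}2,\qquad\Tr(f)=\frac{[n+1]+1}2.$$
\end{theorem}
\begin{proof}
Suppose $\omega\ne1$, so that $k\ge2$. Since $\rho^{k+1}v=v$ and $\omega^{k+1}=\omega$,
$$|1-\omega|\,\|v\|=\|\rho^{k+1}v-\omega^{k+1}v\|\le(k+1)\|\rho v-\omega v\|.$$
If $k=2$ the factor $k+1$ can be replaced by $2$. For then $\omega=-1$, and every cube root of unity is at distance at least $1$ from $-1$. Cancelling $|1-\omega|$ in proposition \ref{near} we obtain
\begin{equation}\label{ineq}
[n-1]\,\|v\|^2\le K\frac{\delta^3[n+1]}{[n][n+2]^2},
\end{equation}
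with $K=4$ for $k=2$ and $K=(k+1)^2$ for $k\ge3$.

Assume $\delta^2\ge5$, so that $q^2>2.618$. By proposition \ref{norm} the left side of (\ref{ineq}) is at least
$$1-\frac{[n-1]}{[n+3]}-\frac{2c}{\delta c'}>1-q^{-4}-\frac{2(1+q^{-10})}{1+q^2}>0.29.$$
For $k=2$ the right side is
$$\frac{4(\delta^4-3\delta^2+1)}{(\delta^2-2)(\delta^2-1)^2(\delta^2-3)^2}<\frac4{(\delta^2-1)(\delta^2-3)^2}\le\frac14.$$
For $k\ge3$ use $[n+1]\le\delta[n]$ and $[n+2]\ge q^{2k-4}[6]$. The right side is at most
$$(k+1)^2q^{8-4k}\frac{\delta^4}{[6]^2}\le16q^{-4}\cdot\frac5{64}<\frac14.$$
This contradiction shows that $4<\delta^2<5$. By \cite{JMS} the subfactor planar algebras in that range are, up to duality and complex conjugation, Temperley-Lieb, Haagerup, extended Haagerup, Asaeda-Haagerup, 3311 and 2221. The last two begin with quadruple points, and Asaeda-Haagerup has $\omega=1$ by \cite{J}. This leaves the two stated exceptions.

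When $\omega=1$ the traces follow from (\ref{jones}) and $[n][n+2]=[n+1]^2-1$.
\end{proof}

As a check, the partition planar algebra has $\Tr(e)=(\delta^4-3\delta^2)/2$ and $\Tr(f)=(\delta^4-3\delta^2+2)/2$ (see \cite{J}). For the Haagerup planar algebra the two sides of (\ref{ineq}) are about $0.018$ and $0.62$.

\subsection{Chirality one.}
By \cite{Po}, $P$ is the standard invariant of an extremal II$_1$ subfactor $N\subset M$. Diagrams are then intertwiners between alternating tensor products of $X={}_NL^2(M)_M$ and $\bar X$, and we omit the tensor signs between bimodules. Put $h_l=p_{2l}$ for $0\le l<k$ and $h_k=y$. The ranges $H_l$ of these projections are inequivalent irreducible $N$-$N$ bimodules. Their sum $H=H_0\oplus\dots\oplus H_k$ has dimension
$$I=[k]^2+\frac{[2k]}\delta=\frac{2[k][k+1]}{\delta}.$$

For $1\le l\le k$ let $\lambda_l=\sqrt{[2l]/\Tr(h_l)}$ and
$$W_l=\lambda_l(h_l\otimes1)(1_{2l-1}\otimes\cup):H_{l-1}X\to H_lX.$$
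Then $W_l^*W_l=p_{2l-1}$. Wenzl's formula gives $W_lW_l^*=h_l\otimes1-p_{2l+1}$ for $l<k$, and (\ref{uni}) gives $W_kW_k^*=h_k\otimes1$. So if $W=\sum W_l$, then $\varepsilon=W+W^*$ is a self-adjoint unitary on $HX$. In the same way the maps $W'_l=\lambda_l(1\otimes h_l)(\cup\otimes1_{2l-1})$ give a self-adjoint unitary $\varepsilon'=W'+W'^*$ on $\bar XH$.

\begin{lemma}\label{commute}
If $\omega=1$ then $\varepsilon$ and $\varepsilon'$ commute on $\bar XHX$.
\end{lemma}
\begin{proof}
The kernel $\mathcal K$ of $\varepsilon'\varepsilon-\varepsilon\varepsilon'$ is invariant under $\varepsilon$ and $\varepsilon'$, since both anticommute with this operator. Note also that $W'W=WW'$. Indeed $h_{l+1}$ absorbs $h_l$, so for $l<k$ both maps are
$$\lambda_l\lambda_{l+1}(1\otimes h_{l+1}\otimes1)(\cup\otimes1_{2l}\otimes\cup)\quad\text{on }\bar XH_{l-1}X,$$
and both vanish on the last two summands.

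We claim that for $0\le l<k$ the range of $p_{2l+2}$ in $\bar XH_lX$ lies in $\mathcal K$. Both $W^*$ and $W'^*$ vanish on it, so there the commutator is $W'^*W-(W'^*W)^*$. On $\bar XH_lX$ we have $W'^*W=\lambda_{l+1}^2\F^{-1}(h_{l+1})$. As $2l+2\le n$, the projection $p_{2l+2}$ is central in $P_{2l+2,-}$. So it suffices that $\F^{-1}(h_{l+1})p_{2l+2}$ be self-adjoint. For $l+1<k$ it is a real multiple of $p_{2l+2}$. For $l+1=k$ there is a further term $b\sigma^{-1}\check R$, and $\sigma=\pm1$. This proves the claim.

The rest of $\bar XH_0X$ is the range of $\cup$. It lies in $\mathcal K$ because $\varepsilon$ and $\varepsilon'$ agree on it: each sends $\cup$ to $\lambda_1(1\otimes h_1\otimes1)(\cup\otimes\cup)$.

Now let $l\ge1$ and suppose that $\bar XH_iX\subset\mathcal K$ for $i<l$. Since $W=\varepsilon-W^*$, the range of $W_l$ lies in $\mathcal K$, and likewise that of $W_l'$. The orthogonal complement of these two ranges in $\bar XH_lX$ is zero if $l=k$. Otherwise it is the range of $(1\otimes p_{2l+1})\wedge(p_{2l+1}\otimes1)=p_{2l+2}$. So $\bar XH_lX\subset\mathcal K$.
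\end{proof}

\begin{theorem}\label{second}
If $\omega=1$ there is an irreducible inclusion of II$_1$ factors $N\subset L$ with $L^2(L)\cong H$ as $N$-$N$ bimodules. Its index is $2[k][k+1]/\delta$.
\end{theorem}
\begin{proof}
For $g\in M$ let $C_g:H\to\bar XH$ be the bounded map $\xi\mapsto g\otimes\xi$, and set $\ell(g)=C_1^*\varepsilon'C_g$. As $\varepsilon'$ is left $M$-linear, $C_{g'}^*\varepsilon'C_g=\ell(g'^*g)$. In particular $\ell(g)^*=\ell(g^*)$. Let $L$ be the von Neumann algebra on $H$ generated by $\ell(M)$ and the left action of $N$. Define $\tilde L$ in the same way from $\varepsilon$ and the right action. By lemma \ref{commute}, $L$ and $\tilde L$ commute.

Let $\Omega$ be the trace vector of $H_0=L^2(N)$. The closure of $L\Omega$ is an $N$-$N$ subbimodule, hence a sum of some of the $H_l$. Since $W'_l\ne0$, some $\ell(g)$ has a nonzero component from $H_{l-1}$ to $H_l$. So $\Omega$ is cyclic for $L$. It is likewise cyclic for $\tilde L$, hence separating for $L$. The only $N$-central vectors in $H$ are multiples of $\Omega$, so $N'\cap L=\mathbb C$. The factor $L$ is finite, as it lies in the commutant of the right action of $N$. The vector state of $\Omega$ is $N$-central, so it is the trace. Thus $H=L^2(L)$. Finally $\Omega$ is cyclic for $\tilde L\subset L'$, so $\tilde L=L'$.
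\end{proof}

The guiding picture is the excluded value $\delta=2$. There $k=2$ and $k=3$ give the functions on the $6$ vertices of the octahedron and the $12$ vertices of the icosahedron. For $\delta>2$ one may think of $L$ as a finite subset of a quantum sphere of Podle\'s \cite{Pod}. For earlier diagrammatic constructions of subfactors from the Asaeda-Haagerup category see \cite{AG}.

We next calculate some dimensions. Define polynomials $U_m$ by $U_m(z+z^{-1})=z^m+z^{m-2}+\dots+z^{-m}$.

\begin{proposition}\label{quad}
Suppose $\omega=1$ and define $F$ by
\begin{equation}\label{F}
F(z+z^{-1})=\sum_{t=0}^{k+1}F_tz^{k+1-2t},\qquad F_t=F_{k+1-t}=\prod_{i=1}^t\frac{[2i-3][2k+4-2i]}{[2i][2k+1-2i]}.
\end{equation}
Then $F$ has $k+1$ distinct real roots, among them $\pm\delta$. To each root $\mu$ corresponds a nonzero $L$-$L$ subbimodule of $L^2(L)\otimes_NL^2(L)$. Their dimensions $w_\mu$ satisfy $w_{-\mu}=w_\mu$, $w_\delta=1$ and
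\begin{equation}\label{moments}
\sum_\mu w_\mu U_{2m}(\mu)=\frac I{[2m+1]}\qquad(0\le m<k).
\end{equation}
\end{proposition}
\begin{proof}
On $HH$ consider the self-adjoint operator
$$\gamma=(1\otimes\cap\otimes1)(\varepsilon\otimes\varepsilon')(1\otimes\cup\otimes1).$$
By lemma \ref{commute} it commutes with $L$ on the first factor and $\tilde L$ on the second. So its eigenspaces are $L$-$L$ subbimodules. Let $w_\mu$ be the dimension of the one with eigenvalue $\mu$. The spectral measure $\nu$ of $\gamma$ at $\Omega\otimes\Omega$ gives $\mu$ the mass $w_\mu/I$. To see this, regard the spectral projection as a 2-box of the planar algebra of $N\subset L$. There $\Omega$ is $I^{-1/4}$ times a cup, so the mass is $I^{-1}$ times the closure of the 2-box.

Let $\zeta_l\in H_lH_l$ be the $N$-central vector obtained by bending the lower strings of $h_l$ up on the right. (Recall that the half turn fixes $h_l$.) Then $\zeta_0=\Omega\otimes\Omega$, $\|\zeta_l\|^2=\Tr(h_l)$, and the $\zeta_l$ span the $N$-central vectors of $HH$. On this span only $W\otimes W'$ and its adjoint contribute to $\gamma$, and the former sends $\zeta_{l-1}$ to $\lambda_l^2\zeta_l$. So in the normalised basis $\gamma$ is tridiagonal, with zero diagonal and positive off-diagonal entries $\gamma_l$ given by
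$$\gamma_l^2=\frac{[2l]^2}{[2l-1][2l+1]}\quad(1\le l<k),\qquad\gamma_k^2=\frac{\delta[2k]}{[2k-1]}.$$
Hence $\nu$ is symmetric and has $k+1$ atoms. The vector $\sum\zeta_l$ has eigenvalue $\delta$ and squared norm $I$, so $w_\delta=1$.

The first formula for $\gamma_l^2$ is the recurrence coefficient of the continuous ultraspherical polynomials $C_l(\mu/2;q^{-2}\,|\,q^{-4})$ of Rogers \cite[\S\S7.4, 7.6]{GR}. In monic form these are
$$\pi_l(z+z^{-1})=\sum_{t=0}^l\pi_{l,t}z^{l-2t},\qquad\pi_{l,t}=\prod_{i=1}^t\frac{[2i-1][2l+2-2i]}{[2i][2l+1-2i]}.$$
The moments of $\nu$ of degree less than $2k$ do not involve $\gamma_k$. So for $m<k$, $\int U_{2m}\,d\nu$ is the coefficient of $\pi_0$ when $U_{2m}$ is expanded in the $\pi_l$. By Rogers' connection formula this coefficient is
$$q^{-2m}\frac{(q^{-2};q^{-4})_m}{(q^{-6};q^{-4})_m}=\frac1{[2m+1]},$$
which proves (\ref{moments}). The characteristic polynomial of the matrix is $\mu\pi_k-\gamma_k^2\pi_{k-1}$. For $1\le t\le k$ its coefficient of $z^{k+1-2t}$ is
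$$\pi_{k,t}+\pi_{k,t-1}-\gamma_k^2\pi_{k-1,t-1}=-\frac{[2k+2]}{[2t][2k+1-2t]}\,\pi_{k,t-1}=F_t.\qedhere$$
\end{proof}

\subsection{Supertransitivity.}
In the next three lemmas $P$ has finite depth and $\omega=1$. Then $N\subset L$ also has finite depth, so each $w_\mu$ is the Perron-Frobenius eigenvalue of a nonnegative integer matrix. Thus $w_\mu$ is an algebraic integer, and its conjugates have absolute value at most $w_\mu$. Similarly $\delta^2$ is a totally positive algebraic integer. So $q$ is a unit, and each of its conjugates is real or on the unit circle.

Let $\mathfrak p$ be a maximal ideal of the ring of algebraic integers. Since $[i+i']=q^{i'}[i]+q^{-i}[i']$, the set of $i$ with $[i]\in\mathfrak p$ is a subgroup $j\mathbb Z$. Call $j$ the \emph{order} of $\mathfrak p$.

For odd $j$ with $3\le j<2k$, add the cases $2m=j-1$ and $2m=j-3$ of (\ref{moments}) and use the symmetry $\mu\mapsto-\mu$. This gives
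\begin{equation}\label{key}
\sum_{\mu>0}w_\mu\,\mu\,U_{j-2}(\mu)=\frac{[k][k+1][j-1]}{[j-2][j]}.
\end{equation}

\begin{lemma}\label{unit}
Let $j$ be odd with $2k/3<j<k$. Then no $\mathfrak p$ has order $j$. In particular, if $j$ is prime then $[j]$ is a unit.
\end{lemma}
\begin{proof}
We have $j\ge3$ and $k+1<2j$. For $t\le(k+1)/2$, each factor $[i]$ in the denominator of (\ref{F}) has either $i$ even and $0<i<2j$, or $i$ odd and $j<i<3j$. In neither case does $j$ divide $i$. So if $\mathfrak p$ has order $j$, all the $F_t$ are integral at $\mathfrak p$, and hence so are the roots $\mu$. The left side of (\ref{key}) is then integral at $\mathfrak p$. The right side is not, since $[j]$ is its only factor in $\mathfrak p$.
\end{proof}

\begin{lemma}\label{small}
If $\delta^2$ is an integer then $k\ne5$ and $k\ne11$.
\end{lemma}
\begin{proof}
Put $\theta=\delta^2-2\ge3$. Then $[3]=\theta+1$, the integer $[7]=\theta^3+\theta^2-2\theta-1$ is odd, and
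$$\psi=[9]/[3]=\theta^3-3\theta+1=[3]^3-3[3]^2+3\ge19.$$
The largest divisor $\psi_0$ of $\psi$ prime to $[3]$ is $\psi/3$ if $3$ divides $\theta+1$, and $\psi$ otherwise. So $\psi_0>1$, and any $\mathfrak p$ containing $\psi_0$ has order $9$. Lemma \ref{unit} now excludes $k=11$.

Let $k=5$. Write $\delta,\mu_1,\mu_2$ for the positive roots of $F$, and put $w_i=w_{\mu_i}$, $u_i=\mu_i^2-2$. In the variable $u=\mu^2-2$ we have $F=u^3-3u+F_1(u^2-2)+F_2u+F_3$, with roots $\theta,u_1,u_2$. Hence
$$\Delta=(u_1-u_2)^2=(F_1+\theta)(F_1-3\theta)-4F_2+12,$$
where $F_1=-[12]/([2][9])$ and $F_2=F_1[10]/([4][7])$. At a prime dividing $\psi_0$ the term $F_1^2$ has strictly the least valuation, and at a prime dividing $[7]$ the term $4F_2$ does. So the denominator of the rational number $\Delta$ is divisible by $[7]\psi_0^2$.

By (\ref{moments}) the numbers $m_i=w_1u_1^i+w_2u_2^i$, for $i=0,1,2$, are rational with denominators dividing $[3][5]$. Since $w_1w_2\Delta=m_0m_2-m_1^2$, the algebraic integer $w_1w_2$ is a positive integer multiple of $[7]\psi_0^2$. On the other hand
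$$w_1+w_2<I/2=(\theta+1)(\psi+\theta)\le\tfrac{22}{19}(\theta+1)\psi.$$
Therefore $\theta^3<[7]<0.34\,(\psi/\psi_0)^2(\theta+1)^2$. This fails for $\theta=3,4$, where $\psi_0=\psi$, and for $\theta\ge5$, where $\psi/\psi_0\le3$.
\end{proof}

Let $J$ be the set of primes $j$ with $2k/3<j<k$.

\begin{lemma}\label{circle}
Let $k\ge4$ and let $\tau$ be an automorphism of $\overline{\mathbb Q}$ with $|\tau q|=1$. Then
$$\prod_{j\in J}|\tau[j]|\ge I^{-1}(4k)^{-3k}.$$
\end{lemma}
\begin{proof}
Let $\pi\phi$ be the argument of $\tau q$, and write $\|\cdot\|$ for the distance to $\mathbb Z$. Then $|\tau[i]|\ge|\sin i\pi\phi|\ge2\|i\phi\|$. If $\|j\phi\|\ge1/(8k)$ for all $j\in J$ we are done. Otherwise $|\phi-l/j|<1/(8kj)$ for some $j\in J$ and $l\in\mathbb Z$. If $j$ divides $l$ then $|\tau[i]|\ge1$ for $1\le i\le k$, and again we are done. In the remaining case, whenever $1\le i\le2k$ and $j\nmid i$, we have $\|i\phi\|\ge3/(4j)$ and so $|\sin i\pi\phi|\ge1/k$.

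As in lemma \ref{unit}, this applies to the denominators in (\ref{F}), and gives $|\tau F_t|\le k^{2t}$ for all $t$. So if $\tau\mu=z+z^{-1}$ for a root $\mu$ of $F$, then $|z|^{\pm2}\le2k^2$. Now $\mu U_{j-2}(\mu)$ is a sum of fewer than $2k$ powers of $z$, with exponents between $-k$ and $k$. Also $\sum_{\mu>0}|\tau w_\mu|\le I/2$. Applying $\tau$ to (\ref{key}) we find
$$|\tau[j]|^{-1}\le k^3\cdot\frac I2\cdot2k\,(2k^2)^{k/2}.$$
Every other member of $J$ contributes a factor at least $1/k$, and the bound follows.
\end{proof}

\begin{theorem}\label{bound}
Let $P$ be triple-single at depth $n$ and of finite depth, and let $d=[\mathbb Q(\delta^2):\mathbb Q]$.\\
(i) If $\delta^2$ is an integer then $n\le6$.\\
(ii) If no conjugate of $\delta^2$ lies in $(0,4)$ then $n\le22$.\\
(iii) In all cases $n\le Cm\log m$, where $m=2+\min(\log\delta^2,d)$ and $C$ is an absolute constant.
\end{theorem}
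\begin{proof}
The two exceptions in theorem \ref{main} have $n\le8$ and irrational index. So we may assume $\omega=1$ and $k\ge4$.

Under the hypothesis of (i) or (ii), every conjugate of $q$ is real. Every conjugate of $[j]$, for odd $j\ge3$, then exceeds $1$, so $J$ is empty by lemma \ref{unit}. There is a prime between $t$ and $6t/5$ for all $t\ge25$ \cite{N}. Together with the primes $3,5,7,11,13,19,23,31$, this shows that $J$ is empty only for $k=5$ and $k=11$. This proves (ii), and (i) follows from lemma \ref{small}.

For (iii), let $h$ be the average of $\big|\log|\tau q|\big|$ over the conjugates $\tau q$ of $q$. Since $q$ is a unit, $h$ is the Weil height of $q^2$. The field $\mathbb Q(\delta^2)$ is abelian \cite{ENO}, and $q^2$ has degree at most $2$ over it. By \cite{AZ} there is an absolute constant $h_0>0$ such that every nonzero number of degree at most $2$ over an abelian number field is a root of unity or has height at least $h_0$. So $h\ge h_0$. Clearly also $h\ge(\log q)/d$. As $\delta<2q$, these two bounds give $(\log\delta)/h=O(m)$.

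By lemma \ref{unit} the average of $\sum_{j\in J}\log|\tau[j]|$ is zero. When $\tau q$ is real, $\log|\tau[j]|\ge(j-1)\big|\log|\tau q|\big|$. Otherwise lemma \ref{circle} applies. Since $I\le\delta^{2k}$ we get
$$h\sum_{j\in J}(j-1)\le2k\log\delta+3k\log4k.$$
By the prime number theorem the sum is at least a constant times $k^2/\log k$ for large $k$. So $k/\log k=O(m+\log k)$ with an absolute implied constant, whence $k=O(m\log m)$.
\end{proof}

\noindent Notes.\\
(i) The partition and Asaeda-Haagerup planar algebras escape these arguments because there is no odd $j$ between $2k/3$ and $k$ when $k\le3$. At $q=1$ the first failure is easy to see: for $k=4$ the weights are $1,\frac{49}9,\frac{64}9,\frac{49}9,1$.

\noindent(ii) Theorem \ref{second} and proposition \ref{quad} do not need finite depth. Whether a triple-single planar algebra with $\omega=1$ and $n\ge8$ exists remains open. If none does, then $(n,\omega)$ takes exactly the five values $(2,1)$, $(4,1)$, $(6,1)$, $(4,-1)$ and $(8,-1)$.

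\end{document}
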